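\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\kk}{\Bbbk}
\newcommand{\w}{\mathbf{w}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\cur}[1]{\langle #1\rangle}

\title{Primitive ideals of quantum affine algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{17B37 (16D60, 16P40, 17B10)}
\keywords{Primitive ideals, shifted quantum affine algebras, truncations, Gelfand--Tsetlin modules, Goldie rank}

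\begin{document}

\begin{abstract}
We classify the primitive ideals of the quantum affine algebra $\U_q(\hat\g)$ at level zero, for every simple Lie algebra $\g$ and transcendental $q$. The answer is given in terms of shifted quantum affine algebras: the non-zero primitive ideals are parametrized, up to sign-twist, by the simple finite-dimensional representations of the algebras $\U_q^\nu(\hat\g)$ with $\nu$ in the coroot lattice. The corresponding quotients are noetherian, and their Goldie ranks are the dimensions of these representations. Along the way we prove that an arbitrary simple representation of $\U_q(\hat\g)$ is either faithful or satisfies truncation relations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Finkelberg and Tsymbaliuk \cite{FT} introduced the shifted quantum affine algebras $\U_q^\nu(\hat\g)$ and their truncations in order to describe quantized $K$-theoretic Coulomb branches. Hernandez \cite{H} constructed their category $\mathcal O$ and its fusion product, and classified their simple finite-dimensional representations. It is now known that each simple object of $\mathcal O$ descends to a truncation \cite{HZ}, and the truncated categories have been studied in depth \cite{VV,KLLPW}.

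In these works the truncations come from geometry and the representations have a highest weight. It is natural to ask through which quotients an \emph{arbitrary} simple representation can factor. This is the problem of classifying primitive ideals. For $U(\g)$ and $\U_q(\g)$ it is the subject of a classical theory, see \cite{Du,J}. For the quantum affine algebra no classification seems to be known, even when $\g=sl_2$.

We solve this problem for the quantum affine algebra $\U=\U_q(\hat\g)$ at level zero (the quantum loop algebra), with $q$ transcendental. Although $\U$ has no shift, the answer involves the shifted algebras in an essential way.

Let $\mathfrak D$ be the set of highest $\ell$-weights $\psi$ of the simple finite-dimensional representations $L(\psi)$ of all the $\U_q^\nu(\hat\g)$, where $\nu=\deg\psi$ runs over the coroot lattice and $\psi$ is normalized by (\ref{norm}) below. This set is explicit (Theorem \ref{hthm}). To $\psi\in\mathfrak D$ we attach a homomorphism from $\U$ to an algebra of $q$-difference operators with coefficients in $\End(L(\psi))$, and we call its kernel $P(\psi)$. Our main result is the following.

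\begin{thm}\label{main}
\begin{enumerate}[label=(\arabic*)]
\item The primitive ideals of $\U$ are $0$ and the non-zero ideals $P(\psi)$, $\psi\in\mathfrak D$.
\item We have $P(\psi)=P(\psi')$ if and only if $\psi=\psi'$, or $\deg\psi\neq0$ and $\psi'$ is a sign-twist of $\psi$.
\item The algebra $\U/P(\psi)$ is noetherian, of Goldie rank $\dim L(\psi)$.
\end{enumerate}
\end{thm}

For $\nu=0$ one finds the annihilators of finite-dimensional representations. All other non-zero primitive ideals come from non-zero shifts. The completely prime ones correspond to polynomial $\ell$-weights (Corollary \ref{cprime}). We also obtain that the truncation relations hold on every simple representation which is not faithful, with no assumption on weights (Theorem \ref{trunc}).

The proof combines three ideas:
\begin{enumerate}[label=(\arabic*)]
\item in a proper quotient of $\U$, a long product of currents vanishes unless two of its spectral parameters differ by a power of $q$;
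\item the universal $R$-matrix bounds the poles of the Cartan--Drinfeld series uniformly on a cyclic module, and makes primitive quotients noetherian;
\item at a generic point of the spectrum of the Cartan--Drinfeld subalgebra, a representation splits into a finite-dimensional part and independent elementary parts.
\end{enumerate}

Let us describe the closest earlier work. The shape of the answer is analogous to Losev's description of primitive ideals of $U(\g)$ through finite-dimensional representations of $W$-algebras \cite{L}. Here the shifted algebras play the role of the $W$-algebras. Biswal and Sierra \cite{BS} proved that proper quotients of enveloping algebras of loop algebras have polynomial growth, which is a classical counterpart of idea (1). The use of the $R$-matrix to obtain truncations in category $\mathcal O$ is due to \cite{H,HZ}, and our noetherianity argument is modeled on the one for quantum function algebras \cite{BG}. The difference operators generalize those of \cite{GKLO,FT}. Gelfand--Tsetlin modules go back to \cite{DFO}, and the idea of moving strands away from a core appears in \cite{KWWY}.

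The paper is organized as follows. In Section \ref{s2} we fix notations and recall the results we need. In Section \ref{s3} we construct and distinguish the ideals $P(\psi)$ (Proposition \ref{inj}). In Section \ref{s4} we establish the identities satisfied by proper quotients (Theorem \ref{ident}). In Section \ref{s5} we prove that proper primitive quotients are truncated and noetherian (Theorem \ref{trunc}). In Section \ref{s6} we complete the classification, and in Section \ref{s7} we compute Goldie ranks.

\section{Currents and Gelfand--Tsetlin modules}\label{s2}

We rewrite the Drinfeld relations in a form adapted to products of currents, and we collect some basic facts on modules.

\subsection{Reminder - Drinfeld relations}
We follow the conventions of \cite{H}. So $\g$ has Cartan matrix $C_{ij}=\alpha_j(\alpha_i^\vee)$, $i,j\in I$, the matrix $B_{ij}=r_iC_{ij}$ is symmetric, and $q_i=q^{r_i}$. For a coweight $\nu$, the algebra $\U^\nu=\U_q^\nu(\hat\g)$ is generated by the $x_{i,r}^\pm$ and the commuting elements $h_{i,m}$, $k_i^{\pm1}$, $(k_i')^{\pm1}$. We set
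$$\phi_i^+(z)=k_i\,e^{(q_i-q_i^{-1})\sum_{m>0}h_{i,m}z^m},\qquad \phi_i^-(z)=z^{\alpha_i(\nu)}k_i'\,e^{-(q_i-q_i^{-1})\sum_{m>0}h_{i,-m}z^{-m}},$$
and $\sum_rD_{i,r}z^r=(\phi_i^+(z)-\phi_i^-(z))/(q_i-q_i^{-1})$.

The algebra $\U$ is the quotient of $\U^{\nu=0}$ by the relations $k_ik_i'=1$. It has a triangular decomposition $\U=\U^-\otimes\U^+\otimes\Hc$, where $\Hc=\CC[k_i^{\pm1},h_{i,m}]$ is the Cartan--Drinfeld subalgebra. We let $\Hc_i$ be the subalgebra attached to the node $i$. An element of $\Hc$ is viewed as a function of $\phi=(\phi_i^\pm(z))_{i\in I}$.

We call $x_i^+,x_i^-,D_i$ \emph{letters}. For a letter $y$ and $f=\sum f_ra^r\in\CC[a^{\pm1}]$, put $y[f]=\sum f_ry_r$. We write $y\cur a$ for the map $f\mapsto y[f]$. Let $A_{j,a}$ be the $\ell$-weight with components
$$(A_{j,a})_i(z)=q^{B_{ij}}\frac{1-aq^{-B_{ij}}z}{1-aq^{B_{ij}}z}.$$
Apart from the Serre relations, the Drinfeld relations give
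\begin{gather}
[x_i^+[f],x_j^-[g]]=\delta_{ij}D_i[fg],\label{r1}\\
(a-q^{\pm B_{ij}}b)\,y\cur a\,x_j^\pm\cur b=(q^{\pm B_{ij}}a-b)\,x_j^\pm\cur b\,y\cur a\qquad(y=x_i^\pm\text{ or }D_i),\label{r2}\\
F(\phi)\,x_j^\pm\cur a=x_j^\pm\cur a\,F(\phi A_{j,a}^{\pm1})\qquad(F\in\Hc).\label{r3}
\end{gather}
Here $F(\phi A_{j,a}^{\pm1})\in\Hc[a^{\pm1}]$. As the quantum Cartan matrix is invertible, for $m\neq0$ there are linear combinations $p_{i,m}$ of the $h_{j,m}$ such that
\begin{equation}\label{pim}[p_{i,m},x_j^\pm[f]]=\pm\delta_{ij}\,x_j^\pm[a^mf].\end{equation}

For a word $\w=y_1\cdots y_n$ and $F=\sum a_1^{m_1}\cdots a_n^{m_n}F_m$ with $F_m\in\Hc$, we put
$$\w[F]=\sum y_{1,m_1}\cdots y_{n,m_n}F_m.$$
By (\ref{r3}), $F\,\w[G]=\w[\sigma_\w(F)G]$ for $F\in\Hc$, where $\sigma_\w$ is the substitution $\phi\mapsto\phi\prod A_{i_s,a_s}^{\pm1}$, with one factor for each letter $x_{i_s}^\pm$ of $\w$.

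For $\gamma=\sum\gamma_i\alpha_i\geq0$, let $\mathrm{Sym}_\gamma$ be the ring of Laurent polynomials in $\gamma_i$ variables of each color $i$, symmetric in each color. The shuffle realization gives the following.

\begin{thm}\cite{NT}\label{shuffle}
The formula $G\cdot\w[F]=\w[GF]$ makes the weight space $\U^\pm_{\pm\gamma}$ a $\mathrm{Sym}_\gamma$-module, isomorphic to a non-zero ideal of $\mathrm{Sym}_\gamma$.
\end{thm}

This is the only place where we use that $q$ is transcendental. Elsewhere it is enough that $q$ is not a root of unity.

\subsection{Reminder - simple representations}
A rational $\ell$-weight is a tuple $\psi=(\psi_i(z))_{i\in I}$ of rational functions, regular and non-zero at $0$. Its degree is the coweight $\nu$ with $\alpha_i(\nu)=\deg\psi_i$. We say that the zero of $1-cz$ has \emph{position} $c$.

\begin{thm}\cite[Theorems 4.12, 6.4]{H}\label{hthm}
For $\psi$ rational of degree $\nu$, the simple $\U^\nu$-module $L(\psi)$ of highest $\ell$-weight $\psi$ has finite-dimensional weight spaces. It is finite-dimensional if and only if each $\psi_i$ is a constant times a product of factors $1-az$ and $(1-aq_i^{-1}z)/(1-aq_iz)$.
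\end{thm}

We call $\psi$ \emph{normalized} if
\begin{equation}\label{norm}\psi_i(0)\cdot\big(z^{-\deg\psi_i}\psi_i(z)\big)(\infty)=(-1)^{\deg\psi_i}\qquad(i\in I).\end{equation}
A \emph{sign-twist} of $\psi$ is its product with some of the constant $\ell$-weights $\epsilon_i=((-1)^{C_{ij}})_{j\in I}$. We write $\psi'\preceq\psi$ if $\psi/\psi'$ is a product of various $A_{i,c}$. By (\ref{pim}), the $A_{i,c}$ are multiplicatively independent, even modulo constants.

\subsection{Gelfand--Tsetlin modules}
Let $\kk\supset\CC$ be an algebraically closed field. A $\U^\nu\otimes\kk$-module $Y$ is a \emph{GT module} if the Cartan--Drinfeld subalgebra acts locally finitely. It is then the sum of its generalized eigenspaces $Y_\phi$. The word ``eigenvector'' always refers to this subalgebra.

Let $E\subset Y$ be a finite-dimensional subspace stable by this subalgebra. By (\ref{pim}), the $f$ such that $x_i^\pm[f]E=0$ form a non-zero ideal of $\kk[a^{\pm1}]$. Hence we get a locally finite decomposition into \emph{components}
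$$x_i^\pm[f]=\sum_{c\in\kk^*}x_i^\pm[f]_c,\qquad x_i^\pm[f]_c\,Y_\phi\subset Y_{\phi A_{i,c}^{\pm1}}.$$
Submodules are stable by the components. By (\ref{r1}), $D_i$ decomposes likewise, with $D_i[fg]_c=[x_i^+[f]_c,x_i^-[g]_c]$. So $\phi_i^\pm(z)$ are expansions of one rational function, and $D_i[\cdot]_c$ encodes its polar part at position $c$. This gives the following.

\begin{lem}\label{pole}
If $\phi$ is an $\ell$-weight of a GT module and $\phi_i$ has a pole at position $c$, then $\phi A_{i,c}$ or $\phi A_{i,c}^{-1}$ is also an $\ell$-weight.
\end{lem}

Call a Laurent polynomial in one variable \emph{admissible} if its two extreme coefficients are invertible. We will produce GT modules with the next lemma.

\begin{lem}\label{integ}
Let $Y$ be a $\U$-module with a commuting right action of a commutative algebra $S$, and let $\eta\in Y$ satisfy $\Hc\eta\subset\eta S$. Assume that each $x_i^\pm\cur a\eta$ is annihilated by an admissible $G_i^\pm\in S[a^{\pm1}]$.
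\begin{enumerate}[label=(\roman*)]
\item For a word $\w$ in the letters $x_i^\pm$, the $S$-module generated by the $\w[F]\eta$ is finitely generated and stable by $\Hc$.
\item $G_i^+G_i^-$ annihilates $D_i\cur a\eta$, and $\Hc\eta\subset\eta S'$ for a finitely generated subalgebra $S'$ of $S$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Use (\ref{r1}) and (\ref{r2}) to move the $s$-th letter to the right end. We see that $\w\eta$ is annihilated by $G(a_s)\prod_{t>s}(a_s-q^{m_t}a_t)$, where $G$ is one of the $G_i^\pm$ and the $m_t$ are integers. By descending induction on $s$, all $a_s^{\pm1}$ are integral over $S$ modulo the annihilator of $\w\eta$. Stability by $\Hc$ follows from (\ref{r3}).

(ii) The product $G_i^+(a)G_i^-(b)$ annihilates both $x_i^+\cur ax_i^-\cur b\eta$ and $x_i^-\cur bx_i^+\cur a\eta$, so the first claim follows from (\ref{r1}). The resulting recurrence expresses all the $D_{i,r}\eta$ through finitely many of them. The $D_{i,r}$ and the $k_i^{\pm1}$ generate $\Hc$.
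\end{proof}

\section{The ideals $P(\psi)$}\label{s3}

We fuse $L(\psi)$ with elementary representations in order to cancel its shift. We then characterize the resulting $\U$-modules and distinguish their annihilators.

\subsection{Elementary representations}
Let $\Lambda_{i,w}$ be the $\ell$-weight of \cite[Section 9.2]{H}:
\begin{gather*}
(\Lambda_{i,w})_i=(1-wq_i^{-1}z)(1-wq_iz),\\
(\Lambda_{i,w})_j=\prod_{s=0}^{-C_{ij}-1}(1-wq_i^{C_{ij}+1+2s}z)^{-1}\qquad(j\neq i).
\end{gather*}
Its degree is $\alpha_i^\vee$. The $\ell$-weight $\hat\Lambda_{i,t}=(t^{-C_{ij}}(\Lambda_{i,t^2})_j)_{j\in I}$ is normalized, and
$$\hat\Lambda_{i,t}/\hat\Lambda_{i,tq_i}=A_{i,t^2q_i},\qquad \hat\Lambda_{i,-t}=\epsilon_i\hat\Lambda_{i,t}.$$

For $t\in\kk^*$, let $E_{i,t}$ have a basis $(e_n)_{n\in\ZZ}$, where $e_n$ is an eigenvector of $\ell$-weight $\hat\Lambda_{i,tq_i^n}^{-1}$. Put $c_n=t^2q_i^{2n+1}$ and
$$x_i^+[f]e_n=-\frac{c_nf(c_n)}{(q_i-q_i^{-1})^2}\,e_{n+1},\qquad x_i^-[f]e_{n+1}=f(c_n)e_n,\qquad x_j^\pm=0\quad(j\neq i).$$
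This is a GT module for $\U^{-\alpha_i^\vee}$. Indeed, (\ref{r1}) is the partial fraction expansion of $\hat\Lambda^{-1}_{i,tq_i^n}$, both sides of (\ref{r2}) vanish for $y=x_i^\pm$, and the Serre relations are trivial.

\subsection{Fusion}
The \emph{support} of a GT module is the union of the $q^\ZZ$-cosets that contain the position of a zero or pole of an $\ell$-weight, or a point at which a current has a non-zero component. Let $M$, $M'$ be GT modules for $\U^\nu$, $\U^{\nu'}$ with disjoint supports. The formulas
\begin{equation}\label{fus}
\begin{gathered}
\phi_i(z)\mapsto\phi_i(z)\otimes\phi_i(z),\qquad x_i^+\cur a\mapsto x_i^+\cur a\otimes1+\phi_i(a^{-1})\otimes x_i^+\cur a,\\
x_i^-\cur a\mapsto1\otimes x_i^-\cur a+x_i^-\cur a\otimes\phi_i(a^{-1})
\end{gathered}
\end{equation}
define a $\U^{\nu+\nu'}$-module $M*M'$. To see this, apply the deformed Drinfeld coproduct $\Delta_u$ of \cite[Section 5.2]{H}. The resulting operators are rational in $u$, and regular at $u=1$ because the supports are disjoint.

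Let $\psi$ be a normalized rational $\ell$-weight over $\CC$, of degree $\alpha_{i_1}^\vee+\cdots+\alpha_{i_d}^\vee$. Call $t\in(\kk^*)^d$ \emph{generic} if the cosets $t_s^2q^\ZZ$ are distinct and avoid the support of $L(\psi)$. Then
$$\G_t(\psi)=L(\psi)*E_{i_1,t_1}*\cdots*E_{i_d,t_d}=\bigoplus_{n\in\ZZ^d}L(\psi)\otimes e_n$$
is a GT module for $\U\otimes\kk$.

This module is simple. Indeed, a submodule is the sum of its intersections with the $L(\psi)\otimes e_n$, since these spaces have no common $\ell$-weight. The components in the cosets $t_s^2q^\ZZ$ map these spaces bijectively onto each other. The other components act on $L(\psi)\otimes e_n$ as the currents of $L(\psi)$, multiplied by invertible functions of $a$.

Assume now that $\psi\in\mathfrak D$. Its degree is dominant, hence a sum of simple coroots, and all nodes occur in this sum if it is non-zero. Let $\mathbb F=\CC(t_1,\dots,t_d)$, and let $\mathcal D=\mathbb F\rtimes\ZZ^d$ be the ring of difference operators for the shifts $t_s\mapsto q_{i_s}t_s$. The action on $L(\psi)\otimes e_n$ is given by rational functions of the $t_sq_{i_s}^{n_s}$. So it comes from a homomorphism
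$$\Phi_\psi:\U\to\End(L(\psi))\otimes\mathcal D,\qquad \Phi_\psi(\Hc)\subset\End(L(\psi))\otimes\mathbb F.$$

\begin{defi} We set $P(\psi)=\ker\Phi_\psi$.\end{defi}

The points $(t_sq_{i_s}^{n_s})_s$, $n\in\ZZ^d$, are Zariski dense. Hence $P(\psi)$ is the annihilator in $\U$ of $\G_t(\psi)$ for every $\kk$ and every generic $t$. Taking $\kk=\CC$ shows that $P(\psi)$ is primitive. It is non-zero because $\Phi_\psi$ is not injective on $\Hc$.

\subsection{A characterization}
Fix nodes $i_1,\dots,i_d$ and elements $t_1,\dots,t_d\in\kk$ algebraically independent over $\CC$. A GT module $Y$ for $\U\otimes\kk$ is \emph{of type $t$} if the following two conditions hold.
\begin{enumerate}[label=(\alph*)]
\item Each $\ell$-weight has the form $\psi'\prod_s\hat\Lambda^{-1}_{i_s,\,t_sq_{i_s}^{n_s}}$ with $\psi'$ defined over $\CC$. We denote the corresponding space by $Y_{\psi',n}$.
\item On $Y_{\psi',n}$, the only components at points outside $\CC$ are those of $x_{i_s}^\pm$ at $c=t_s^2q_{i_s}^{2n_s\pm1}$. On eigenvectors they satisfy $x_{i_s}^\pm[f]_c=f(c)X_s^\pm$, where $X_s^\pm=x_{i_s}^\pm[1]_c$.
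\end{enumerate}
For instance $\G_t(\psi)$ is of type $t$. A \emph{highest vector} is a non-zero eigenvector in some $Y_{\psi,0}$ which is killed by the components of the $x_i^+$ at all points of $\CC^*$.

\begin{prop}\label{char} Let $Y$ be of type $t$.
\begin{enumerate}[label=(\roman*)]
\item If $Y$ is simple and has a highest vector in $Y_{\psi,0}$, then $Y\simeq\G_t(\psi)$.
\item If $Y\neq0$ and only finitely many $\psi'$ occur in it, then $Y$ has a submodule isomorphic to $\G_t(\psi)$ for some $\psi\in\mathfrak D$.
\end{enumerate}
\end{prop}

\begin{proof}
By (b) and (\ref{r1}), $X_s^\mp X_s^\pm=\mp D_{i_s}[1]_c$ with $c$ as in (b). This operator is invertible, since its eigenvalue comes from the residue at a simple pole. So the $X_s^\pm$ are bijections between the spaces $Y_{\psi',n}$ with $\psi'$ fixed. By (b) and (\ref{r3}) they preserve eigenvectors.

Let $y\in Y_{\psi,0}$ be a highest vector, and let $Y'$ be the submodule it generates. We claim that
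\begin{equation}\label{one}Y'_{\psi,0}=\kk y,\qquad\text{and}\qquad Y'_{\psi',n}\neq0\ \Rightarrow\ \psi'\preceq\psi.\end{equation}
The space $Y'$ is spanned by products of components applied to $y$. By (\ref{r1}) and (\ref{r2}), components in different cosets commute up to invertible functions of the spectral parameters. So we may apply first the components at points of $\CC^*$, then the $X_1^\pm$, then the $X_2^\pm$, and so on. In the first group we move the $x^+$ to the right, and we are left with products of $x^-$ only. This gives the second assertion, and shows that the first group acts by a scalar when $\psi'=\psi$. A word in $X_s^\pm$ with equally many signs of each kind acts on an eigenvector by a scalar, by the formula for $X_s^\mp X_s^\pm$. This proves (\ref{one}).

(i) Let $y'$ be a highest vector of $\G_t(\psi)$ in the same $\ell$-weight. Apply (\ref{one}) to $(y,y')\in Y\oplus\G_t(\psi)$. The submodule it generates contains neither $(y,0)$ nor $(0,y')$. Both summands being simple, it is the graph of an isomorphism.

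(ii) Every non-zero submodule has a highest vector: take a maximal $\psi'$ occurring in it, and use the $X_s^\pm$ to reach $n=0$. Choose a highest vector $y\in Y_{\psi,0}$ with $\psi$ minimal. By (\ref{one}), every non-zero submodule of $Y'$ contains $y$. So $Y'$ is simple, and $Y'\simeq\G_t(\psi)$ by (i). Then $L(\psi)$ has finitely many $\ell$-weights, so it is finite-dimensional by Theorem \ref{hthm}.
\end{proof}

Part (i) shows in particular that $P(\psi)$ does not depend on the order of $i_1,\dots,i_d$.

\begin{prop}\label{inj} Part (2) of Theorem \ref{main} holds.\end{prop}

\begin{proof}
Suppose $\deg\psi\neq0$ and let $i\in I$. Choose $s$ with $i_s=i$, and let $t'$ be obtained from $t$ by changing the sign of $t_s$. Proposition \ref{char}(i) gives $\G_{t'}(\psi)\simeq\G_t(\epsilon_i\psi)$. Hence $P(\psi)=P(\epsilon_i\psi)$.

Conversely, for an $\ell$-weight $\psi'$ of $L(\psi)$, let $\p_{\psi'}$ be the kernel of the character $\psi'\prod_s\hat\Lambda_{i_s,t_s}^{-1}:\Hc\to\mathbb F$. These primes have dimension $d$, and they are the minimal primes over $P(\psi)\cap\Hc$. The prime $\p_{\psi'}$ determines its generic point up to conjugation over $\CC$. The zeros and poles of this point outside $\CC$ determine the pairs $(i_s,t_s^2)$. So $\p_{\psi'}$ determines $\psi'$ up to sign-twist, and exactly if $d=0$. Finally, $\psi$ is singled out among the $\psi'$ by the fact that all $\psi/\psi'$ are products of various $A_{i,c}$, a condition which can be read modulo constants.
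\end{proof}

\section{Identities in proper quotients}\label{s4}

We show that every non-zero ideal contains identities of a simple form. We deduce that every proper primitive quotient has a faithful GT module.

\subsection{Products of currents}
Fix a non-zero ideal $J$ of $\U$. We say that $F\in\Hc[a_1^{\pm1},\dots,a_n^{\pm1}]$ \emph{kills} the word $\w$ if $\w[FG]\in J$ for all Laurent polynomials $G$. These $F$ form an ideal. We call $F$ \emph{scalar} if its coefficients lie in $\CC$, and \emph{diagonal} if it is a product of factors $a_s-q^ma_t$ with $s\neq t$ and $m\in\ZZ$. Relations (\ref{r1})--(\ref{r3}) give two rules, valid when $F$ kills $\w$.
\begin{enumerate}[label=(K\arabic*)]
\item A rearrangement of $\w$ is killed by $\Delta F$, where $\Delta$ is diagonal and only involves the pairs of letters that are exchanged.
\item $F$ kills $\w'\w$, and $\sigma_{\w'}(F)$ kills $\w\w'$.
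\end{enumerate}

\begin{thm}\label{ident}
Every sufficiently long word in the letters $x_i^\pm$ is killed by a diagonal polynomial.
\end{thm}

The proof relies on two lemmas.

\begin{lem}\label{start} Some word is killed by a non-zero $F$.\end{lem}

\begin{proof}
Take a non-zero weight vector $u\in J$ and write $u=\sum u_{\beta,\gamma}$ with $u_{\beta,\gamma}\in M_{\beta,\gamma}=\U^-_{-\beta}\U^+_\gamma\Hc$. The difference $\gamma-\beta$ is constant. Fix a maximal pair $(\beta,\gamma)$ with $u_{\beta,\gamma}\neq0$, and put $\mathrm{Sym}=\mathrm{Sym}_\beta\otimes\mathrm{Sym}_\gamma$.

By (\ref{pim}), $\operatorname{ad}p_{i,m}$ acts on each $M_{\beta',\gamma'}$ as the multiplication by $\sum b^m-\sum a^m$. Here $b$ and $a$ run over the variables of color $i$ attached to $\U^+$ and to $\U^-$ respectively. So $J$ is stable by the supersymmetric Schur functions $s_\lambda(b/a)$.

We use two properties of these functions \cite[Section 6]{BR}. Let $\lambda$ run over the partitions with $\lambda_{\gamma_i}\geq\beta_i\geq\lambda_{\gamma_i+1}$ (the first inequality is omitted if $\gamma_i=0$). In $(\gamma_i,\beta_i)$ variables, the $s_\lambda(b/a)$ span all products of $\prod(b-a)$ by a polynomial symmetric in $a$ and in $b$. In $(\gamma_i-k,\beta_i-k)$ variables with $k\geq1$, they vanish.

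Apply this at every node, for $m>0$ and for $m<0$. Every other pair $(\beta',\gamma')$ occurring in $u$ has fewer variables at some node. So there is a non-zero $\rho\in\mathrm{Sym}$ with $\rho\,\mathrm{Sym}\cdot u_{\beta,\gamma}\subset J$.

By Theorem \ref{shuffle}, $M_{\beta,\gamma}$ is isomorphic to an ideal of the domain $\mathrm{Sym}\otimes\Hc$. Hence $F_0M_{\beta,\gamma}\subset(\mathrm{Sym}\otimes\Hc)u_{\beta,\gamma}$ for some $F_0\neq0$. Then $\rho F_0$ kills any word made of letters $x^-$ of total weight $-\beta$ followed by letters $x^+$ of total weight $\gamma$.
\end{proof}

\begin{lem}\label{moves} Let $\w$ be a word and $F\neq0$.
\begin{enumerate}[label=(\alph*)]
\item If $F$ kills $\w x_i^\pm$, then $\w D_i$ is killed by a non-zero $F'$. If $F$ is scalar, so is $F'$.
\item If $F$ kills $\w D_i$, then $\w$ is killed by a non-zero $F'$. If $F$ has its coefficients in $\Hc_i$, so does $F'$.
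\item If $F$ kills $\w$, there is a word $\w'$ in the letters $x_j^+$, $j\in I$, such that $\w\w'$ is killed by a non-zero scalar polynomial. If $F$ has its coefficients in $\Hc_i$ and $B_{ij}\neq0$, one can instead take $\w'$ to be a power of $x_j^+$, or a power of $x_j^-$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $a$ be the variable of $x_i^\pm$, and $b$ the variable of a new letter $x_i^\mp$. The word $\w x_i^\pm x_i^\mp$ is killed by $\sigma_{x_i^\mp}(F)$. The word $\w x_i^\mp x_i^\pm$ is killed by $\Delta F$, where $\Delta$ only involves $b$ and the variables of $\w$. Both polynomials remain non-zero at $b=a$. By (\ref{r1}), their product at $b=a$ kills $\w D_i$.

(b) Expand $F=\sum_kF_ka^k$ in the variable $a$ of $D_i$. Then $F'=\sum_kF_kD_{i,k+r}$ kills $\w$ for every $r$. For $r\gg0$ it is non-zero, because its last term is the only one involving the corresponding $h_{i,k+r}$.

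(c) The polynomial $F$ involves finitely many of the generators $k_i,h_{i,m}$. We regard them as coordinates on a group $\Gamma$, the product of a torus and a vector group, whose law is the multiplication of $\ell$-weights. Let $\Gamma_0\subset\Gamma$ be the semigroup generated by the $A_{j,b}^{\pm1}$ attached to the allowed letters, with $b\in\CC^*$. The $k_i$-coordinate of $A_{j,b}$ is $q^{B_{ij}}$, and its $h_{i,m}$-coordinate is $[mC_{ij}]_{q_i}b^m/m$. So no non-trivial multiplicative or additive character vanishes on $\Gamma_0$. The closure of $\Gamma_0$ is a subgroup, hence $\Gamma_0$ is dense.

Therefore the finite-dimensional span $E$ of the $\Gamma$-translates of $F$ has a basis of $\Gamma_0$-translates. These are specializations of $\sigma_{\w_1}(F),\dots,\sigma_{\w_e}(F)$ for certain words $\w_1,\dots,\w_e$, which we write in disjoint sets of variables $b$. The determinant $\delta(b)$ of these $e$ elements in a basis of $E$ is a non-zero scalar polynomial.

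Put $\w'=\w_1\cdots\w_e$. By (K1) and (K2), there is a diagonal $\Delta$ such that all $\Delta\,\sigma_{\w_k}(F)$ kill $\w\w'$. Hence so do the elements of $\Delta\delta E$. The elements of $E$ have no common zero in $\Gamma$ over the algebraic closure of $\CC(a_1,\dots,a_n)$, since $E$ is non-zero and invariant by translations. So the ideal they generate contains a non-zero scalar polynomial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ident}]
We use (K1) freely to rearrange letters. By Lemma \ref{start}, and then by (a) and (b) of Lemma \ref{moves}, the empty word is killed by a non-zero element. By (c) and (a), some word in the letters $D_i$ is killed by a non-zero scalar polynomial.

In such a word, when $B_{ij}\neq0$, (b) and (c) allow us to replace all the letters $D_i$ by letters $x_j^+$, or by letters $x_j^-$. Then (a) turns these into letters $D_j$. The Dynkin diagram is connected. So for each letter $y=x_j^\pm$, some power $y^n$ is killed by a non-zero scalar polynomial $F$.

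For $N\geq n$, the word $y^N$ is killed by $\Delta F(a_{s_1},\dots,a_{s_n})$ for all distinct $s_1,\dots,s_n$, with $\Delta$ diagonal. If $N$ is large, $F$ cannot vanish on all $n$-tuples of distinct elements of a set with $N$ elements. By the Nullstellensatz, a power of $\Delta\prod_{s<t}(a_s-a_t)$ kills $y^N$. Finally, a long word contains some letter at least $N$ times, and we conclude by (K1) and (K2).
\end{proof}

\subsection{Existence of a faithful GT module}
From now on and until the end of Section \ref{s6}, $P$ is a non-zero primitive ideal and $R=\U/P$. As $R$ has countable dimension, the endomorphisms of a simple $R$-module are scalars. In particular the center of $R$ is $\CC$.

\begin{lem}\label{closed} For a field $\kk\supset\CC$, every non-zero ideal of $R\otimes\kk$ has a non-zero intersection with $R$.\end{lem}

\begin{proof}
This is a standard argument. Take a non-zero element $\sum r_j\otimes\lambda_j$ of the ideal with the least number of terms. By minimality, $r_1\mapsto r_j$ extends to a bimodule map $\theta:Rr_1R\to R$. Let $V$ be a faithful simple module. The formula $\sum u_kv_k\mapsto\sum\theta(u_k)v_k$, with $u_k\in Rr_1R$ and $v_k\in V$, defines an endomorphism of $V$. It is well defined because $u\sum\theta(u_k)v_k=\theta(u)\sum u_kv_k$ for $u\in Rr_1R$. This endomorphism is a scalar, so $r_j\in\CC r_1$, and there is only one term.
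\end{proof}

\begin{prop}\label{gt}
For some algebraically closed field $\kk\supset\CC$, the algebra $R\otimes\kk$ has a faithful GT module generated by an eigenvector.
\end{prop}

\begin{proof}
Apply Theorem \ref{ident} to $J=P$. There is a longest word $\w$ in the $x_i^\pm$, possibly empty, which is not killed by any diagonal polynomial. Let $O=\CC[a_1^{\pm1},\dots,a_n^{\pm1}]$ be its ring of variables. All the words $x_i^\pm\w$ are killed by one diagonal polynomial. We factor it as $G\Delta$, with $\Delta\in O$ diagonal and $G$ a product of factors $a_0-q^ma_s$. So $G\in O[a_0^{\pm1}]$ is admissible.

The space $\operatorname{Hom}_\CC(O,R)$ is a left $R$-module, with a commuting right action of $S=O\otimes\Hc$. It contains the non-zero element $\eta:F\mapsto\w[\Delta F]$. We have $F\eta=\eta\,\sigma_\w(F)$ for $F\in\Hc$, and $G$ annihilates each $x_i^\pm\cur{a_0}\eta$. So Lemma \ref{integ} applies. As $O$ and $\sigma_\w(\Hc)$ generate $S$, the algebra $S$ acts on $R\eta S$ through a finitely generated quotient.

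Let $\mathfrak q\subset S$ be maximal among the annihilators of non-zero elements of $R\eta S$. It is prime, and the elements it kills form a non-zero $R$-submodule $H$, torsion-free over $S/\mathfrak q$. Let $\kk$ be an algebraic closure of the fraction field of $S/\mathfrak q$. By Lemma \ref{integ}(i), $H\otimes_S\kk$ is a non-zero GT module.

A non-zero element of $H$ has a non-zero value in the prime ring $R$, so it generates a faithful $R$-module. The same then holds in $H\otimes_S\kk$. Take the submodule generated by an eigenvector. It is faithful over $R\otimes\kk$ by Lemma \ref{closed}.
\end{proof}

\section{Primitive quotients are truncated}\label{s5}

We combine Proposition \ref{gt} with the universal $R$-matrix to establish the truncation relations and the noetherianity of $R$.

\subsection{Reminder - the universal $R$-matrix}
Put
$$\sA_i(z)=\exp\Big(\sum_{m>0}\frac{q_i^m-q_i^{-m}}{m}\,p_{i,-m}z^m\Big)\in\Hc[[z]].$$
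By (\ref{pim}),
\begin{equation}\label{Ax}\sA_i(z)\,x_j^\pm\cur a=x_j^\pm\cur a\,\sA_i(z)\Big(\frac{1-zq_i^{-1}/a}{1-zq_i/a}\Big)^{\pm\delta_{ij}}.\end{equation}
Up to normalization and a change of variable, $\sA_i(z)$ is the series $A_i^{\mathcal Z,-}$ of \cite[Section 10]{H}, whose polynomiality defines the truncations.

Let $e_j,f_j,k_j^{\pm1}$, $j\in I\sqcup\{0\}$, be the Chevalley generators, with $\Delta(e_j)=e_j\otimes1+k_j\otimes e_j$ and $\Delta(f_j)=f_j\otimes k_j^{-1}+1\otimes f_j$. We use the following facts from \cite{Be,Da}, see also \cite[Section 7]{FH}.
\begin{enumerate}[label=(R\arabic*)]
\item The universal $R$-matrix satisfies $\Rc\Delta=\Delta^{op}\Rc$ and the Yang--Baxter equation.
\item Up to a Cartan factor $\Rc^\infty$, it is a sum of terms whose first factor has non-negative degree in the affine root lattice. The term of degree $0$ is $1$, and the term of degree $\alpha_j$ is a non-zero multiple of $e_j\otimes f_j$.
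\item $\Rc=\Rc^+\Rc^0\Rc^-\Rc^\infty$. The first tensor factors of $\Rc^+-1$ (resp.\ $\Rc^--1$) have positive (resp.\ negative) weights, and $\Rc^0=\exp\big(-\sum_{i,m>0}(q_i-q_i^{-1})h_{i,m}\otimes p_{i,-m}\big)$.
\item $\Delta(x_{j,r}^-)\in1\otimes x_{j,r}^-+\sum_{\gamma>0}\U_{-\gamma}\otimes\U_{\gamma-\alpha_j}$.
\item The subalgebra generated by the $f_j$ and $k_j^{\pm1}$ contains the $x^\pm_{i,-m}$ and the $h_{i,-m}$ for $m>0$.
\end{enumerate}

Let $V_i$ be the fundamental representation whose highest vector $v_+$ has $\phi_i$-eigenvalue $q_i(1-q_i^{-1}z)/(1-q_iz)$. Evaluate the first factor of $\Rc^{-1}$ on $V_i$ with spectral parameter $z$. The result is $\kappa_iL_i(z)$ with $L_i(z)\in\End(V_i)\otimes\U[[z]]$. Here $\kappa_i$ is a fractional monomial in the $k_j$, coming from $\Rc^\infty$. Conjugation by $\kappa_i$ rescales weight vectors. So this factor only changes non-zero scalar coefficients in the relations below, and we omit it.

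For $\xi\in V_i^*$ and $x\in V_i$, let $L_{\xi,x}$ be the corresponding entry of $L_i(z)$. Let $v_+^*$ be the weight covector dual to $v_+$. By (R3),
$$L_{v_+^*,v_+}=\sA_i(z).$$

\begin{lem}\label{bimod}
There are finitely many $u_s\in\U$ such that $\sum_s\U[z^{\pm1}]\sA_i(z)u_s$ contains $\sA_i(z)\U$ and all the entries of $L_i(z)$.
\end{lem}

\begin{proof}
By (R1), for $u\in\U$ we have
\begin{equation}\label{inter}\sum L_{\xi,u_{(2)}x}\,u_{(1)}=\sum u_{(2)}\,L_{\xi u_{(1)},x}.\end{equation}
Let $\mathcal B$ be the $\U[z^{\pm1}]$-bimodule generated by $\sA_i(z)$. Take $\xi=v_+^*$ and $u=x_{j,r}^-$. By (R4), $L_{\xi,ux}$ lies in the bimodule generated by entries $L_{\xi,x'}$ with $x'$ of higher weight than $ux$. By induction on the weight, $L_{v_+^*,x}\in\mathcal B$ for all $x$.

Now take for $u$ a Chevalley generator. We see that the $\xi$ such that $L_{\xi,x}\in\mathcal B$ for all $x$ form a submodule of $V_i^*$. So all the entries lie in $\mathcal B$. Let the $u_s$ be the right factors occurring in expressions of these finitely many entries. Relation (\ref{inter}) for Chevalley generators also shows that the left $\U[z^{\pm1}]$-module generated by the entries is stable by right multiplication by $\U$. It contains $\sA_i(z)$, hence $\sA_i(z)\U$.
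\end{proof}

\subsection{Polynomiality and noetherianity}
Let $R^0$ be the image of $\Hc$ in $R$.

\begin{thm}\label{trunc}
\begin{enumerate}[label=(\roman*)]
\item There are series $g_i(z)\in1+z\CC[[z]]$ such that $A_i(z)=g_i(z)\sA_i(z)$ is a polynomial in $R^0[z]$ with invertible leading coefficient. Moreover
\begin{equation}\label{kill}x_i^\pm\cur a\,A_i(aq_i^{\mp1})=0\quad\text{in }R.\end{equation}
\item The algebra $R^0$ is finitely generated, and $R$ is noetherian.
\end{enumerate}
\end{thm}

\begin{proof}
(i) Let $N$ be the module of Proposition \ref{gt}, generated by the eigenvector $v$. Let $\lambda(z)$ be the eigenvalue of $\sA_i(z)$ on $v$. By (\ref{Ax}), for each $v'\in N$ the series $\lambda(z)^{-1}\sA_i(z)v'$ is a rational function, regular at $0$ and at $\infty$.

Let $\pi(z)$, with $\pi(0)=1$, be a common denominator for the finitely many vectors $v'=u_sv$ given by Lemma \ref{bimod}. By that lemma, $\pi(z)\lambda(z)^{-1}\sA_i(z)v'$ has no pole in $\kk^*$ for any $v'\in N$. So it is a polynomial of degree at most $\deg\pi$. As $N$ is faithful, $\pi(z)\lambda(z)^{-1}\sA_i(z)$ is a polynomial over $R\otimes\kk$. We obtain $g_i$ by applying to the coefficients of $\pi/\lambda$ a $\CC$-linear map $\kk\to\CC$ that fixes $1$.

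Clear the denominator in (\ref{Ax}) to get an identity of polynomials in $z$. Substituting $z=aq_i^{\mp1}$ gives (\ref{kill}). Comparing top coefficients shows that the leading coefficient $T_i$ of $A_i(z)$ satisfies $T_ix_{j,r}^\pm=q_i^{\mp2\delta_{ij}}x_{j,r}^\pm T_i$. So $T_i$ is a non-zero normal element of a prime ring, and it is not nilpotent. Some power of $T_i$ times a monomial in the $k_j^{\pm1}$ is central, hence is a non-zero scalar. So $T_i$ is invertible.

(ii) By (\ref{kill}), Lemma \ref{integ} applies to $\eta=1\in R$ and $S=R^0$. So $R^0$ is finitely generated.

By Lemma \ref{bimod}, each $g_i(z)L_i(z)$ is a polynomial over $R$. Let $\mathcal X$ be the finite set of coefficients of its entries in weight bases, for all $i\in I$. By (R2), the subalgebra generated by $\mathcal X$ and the $k_j^{\pm1}$ contains the $f_j$. By (R5) it contains the $x_{i,-m}^\pm$ for $m>0$ and the coefficients of $A_i(z)$. It also contains $T_i^{-1}$, by the previous paragraph. By (\ref{kill}) it contains all the $x_{i,r}^\pm$. So it is equal to $R$.

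Let $X\in\mathcal X$ be the coefficient of $z^n$ in the entry whose row and column have weights $\mu$ and $\mu'$. Put $\delta(X)=Hn+\operatorname{ht}(\mu-\mu')$, where $H$ is a large constant. The Yang--Baxter equation gives
$$\Rc_{ij}(z/w)\,L_j(w)L_i(z)=L_i(z)L_j(w)\,\Rc_{ij}(z/w),$$
where $\Rc_{ij}(z/w)$ is the image of $\Rc$ in $\End(V_i\otimes V_j)[[z/w]]$. This relation is preserved when we multiply by $g_i(z)g_j(w)$. By (R2), $\Rc_{ij}(0)$ is an invertible diagonal matrix plus terms that raise the weight in $V_i$. Taking coefficients, we get for $X,Y\in\mathcal X$
$$YX\in\CC^*XY+\sum_{X',Y'\in\mathcal X,\ \delta(X')<\delta(X)}(\CC X'Y'+\CC Y'X').$$

Order $\mathcal X$ compatibly with $\delta$, and add the $k_j^{\pm1}$, which commute with all generators up to scalars. We obtain generators $u_1,\dots,u_m$ of $R$ such that, for $k<l$,
$$u_lu_k\in\CC^*u_ku_l+\sum_{s<k}\sum_{s'}(\CC u_su_{s'}+\CC u_{s'}u_s).$$
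Any algebra with such generators is noetherian \cite[Proposition I.8.17]{BG}.
\end{proof}

\section{Classification of primitive ideals}\label{s6}

We study $R$ at a generic point of $\operatorname{Spec}R^0$, and we recognize there one of the modules $\G_t(\psi)$.

\subsection{Strands}
Let $\phi$ be a $\kk$-point of $\operatorname{Spec}R^0$. By Lemma \ref{integ}(ii), it is a rational $\ell$-weight. Write the value of $A_i(z)$ at $\phi$ as $\prod_w(1-z/w)$. We call the pairs $(i,w)$, counted with multiplicity, the \emph{strands} of $\phi$. Their number does not depend on $\phi$, since the $T_i$ are invertible.

The value of $\sA_j(z)$ at $\Lambda_{i,w}^{-1}$ is $(1-z/w)^{\delta_{ij}}$. So the value of $\sA_j(z)$ at $\phi\prod\Lambda_{i,w}$ is $g_j(z)^{-1}$. The values of the $\sA_j(z)$ determine a rational $\ell$-weight up to constants. Hence there is a rational $\ell$-weight $Z$ over $\CC$, independent of $\phi$, such that
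\begin{equation}\label{Z}\phi=\mathrm{const}\cdot Z\prod_{\text{strands }(i,w)}\Lambda_{i,w}^{-1}.\end{equation}
The constants are determined up to sign by $\phi_j(0)\phi_j(\infty)=1$.

By (\ref{Ax}), if $\phi A_{i,c}^{\pm1}$ is also a point of $\operatorname{Spec}R^0$, then $(i,cq_i^{\mp1})$ is a strand of $\phi$, and it is replaced by $(i,cq_i^{\pm1})$.

\begin{lem}\label{step}
Let $\phi$ be an $\ell$-weight of a GT module for $R\otimes\kk$, let $(i,w)$ be a strand of $\phi$, and fix a sign $\pm$. Assume that no strand of $\phi$, and no zero or pole of $Z$, has position $wq^{\pm m}$ with $0<m\leq6$. Then the module has an $\ell$-weight in which $(i,w)$ is replaced by $(i,wq_i^{\pm2})$ and the other strands are unchanged.
\end{lem}

\begin{proof}
We treat the sign $+$, the other case being symmetric. In (\ref{Z}), the strand $(i,w)$ gives a pole of $\phi_i$ at position $wq_i$. A strand $(j,w')$ with $j\neq i$ gives zeros of $\phi_i$ at positions $w'q^m$ with $|m|\leq -B_{ij}-r_j<r_i$. So, by the assumption, this pole is not cancelled. By Lemma \ref{pole}, one of $\phi A_{i,wq_i}^{\pm1}$ is an $\ell$-weight. The exponent $-1$ would require a strand $(i,wq_i^2)$, which is excluded.
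\end{proof}

\subsection{The generic module}
Let $\p$ be a minimal prime of $R^0$ of maximal dimension $d$. Let $\kk$ be an algebraic closure of its residue field, and let $\phi^0$ be the corresponding $\kk$-point.

\begin{lem}\label{generic}
There is a GT module $N$ for $R\otimes\kk$, generated by an eigenvector of $\ell$-weight $\phi^0$, all of whose non-zero submodules are faithful over $R$.
\end{lem}

\begin{proof}
Consider the left $R$-module $R_\p=R\otimes_{R^0}R^0_\p$. Each of its non-zero elements $us^{-1}$ generates a faithful module. Indeed, let $J$ be an ideal of $R$ with $Jus^{-1}=0$. The left ideal $Ju$ is finitely generated by Theorem \ref{trunc}. So $Jus'=0$ for some $s'\in R^0\setminus\p$. As $us'\neq0$ and $R$ is prime, $J=0$.

The Artinian ring $R^0_\p\subset R_\p$ contains an element $v\neq0$ with $v\p=0$. The module $RvR^0_\p$ is a right vector space over the residue field. We let $N$ be its extension of scalars to $\kk$. It is a GT module by (\ref{kill}) and Lemma \ref{integ}(i).
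\end{proof}

The strands of any $\ell$-weight of $N$ are obtained from those of $\phi^0$ by multiplying the positions by powers of $q$. Call a strand \emph{constant} if its position is in $\CC$.

\begin{prop}\label{free}
The point $\phi^0$ has exactly $d$ non-constant strands, and their positions are algebraically independent over $\CC$. The constant strands of the $\ell$-weights of $N$ range over a finite set.
\end{prop}

\begin{proof}
Let $b$ be the number of non-constant strands. By (\ref{Z}), the residue field of $\p$ is algebraic over the field generated by their positions. So $d\leq b$, and equality implies algebraic independence.

Start from any $\ell$-weight of $N$. Number its non-constant strands $(i_s,w_s)$ so that, within a $q^\ZZ$-coset, the exponents of $q$ weakly decrease. These cosets contain no zero or pole of $Z$. By Lemma \ref{step} we can move the first strand to $w_1q_{i_1}^{2n_1}$, then the second to $w_2q_{i_2}^{2n_2}$, and so on, provided $n_s\geq3n_{s+1}+4$ for all $s<b$ and $n_b\geq0$. The resulting tuples of positions are Zariski dense in $(\kk^*)^b$. The corresponding $\ell$-weights are points of $\operatorname{Spec}(R^0\otimes\kk)$, which has dimension $d$. So $b=d$.

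Suppose that the constant strands take infinitely many positions. They lie in finitely many cosets. So in some $\ell$-weight of $N$, the last or the first strand of one of these cosets lies beyond all the zeros and poles of $Z$ in that coset. By Lemma \ref{step} it can be moved indefinitely, independently of the $d$ non-constant strands. Then $\operatorname{Spec}(R^0\otimes\kk)$ has dimension at least $d+1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Let $(i_s,t_s^2)$, $1\leq s\leq d$, be the non-constant strands of $\phi^0$. We claim that $N$ is of type $t$.

By (\ref{Z}), each $\ell$-weight of $N$ has the form $\psi'\prod_s\hat\Lambda^{-1}_{i_s,\,t_sq_{i_s}^{n_s}}$, where $\psi'$ is normalized and has its zeros and poles in $\CC$. By (\ref{norm}), $\psi'$ is then defined over $\CC$. This is condition (a). Condition (b) follows from (\ref{kill}), because the non-constant roots of the $A_i(z)$ are simple.

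By Proposition \ref{free}, only finitely many $\psi'$ occur. By Proposition \ref{char}(ii), $N$ has a submodule $\G_t(\psi)$ with $\psi\in\mathfrak D$. By Lemma \ref{generic} this submodule is faithful over $R$. Hence $P=P(\psi)$.

We saw in Section \ref{s3} that each $P(\psi)$ is a non-zero primitive ideal. It remains to see that $0$ is primitive. Take a character of $\Hc$ which is not a rational $\ell$-weight, and the simple $\U$-module with this highest $\ell$-weight. Its annihilator is $0$, since for a non-zero primitive ideal all points of $\operatorname{Spec}R^0$ are rational.
\end{proof}

\section{Goldie ranks}\label{s7}

We complete the proof of Theorem \ref{main} by recovering $\dim L(\psi)$ from the ring $R=\U/P(\psi)$.

\begin{proof}[Proof of Theorem \ref{main}(3)]
The ring $R$ is noetherian by Theorem \ref{trunc}. Let $r$ be its Goldie rank and $n=\dim L(\psi)$. We view $R$ as a subring of $\End(L(\psi))\otimes\mathcal D$, hence of the $n\times n$ matrices over the skew field of fractions of $\mathcal D$. By the Faith--Utumi theorem \cite[Section 3.2]{MR}, $R$ has a nilpotent element of index $r$. So $r\leq n$.

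Let $\Sigma\subset R^0$ be the complement of the union of the minimal primes $\p_{\psi'}$, introduced in the proof of Proposition \ref{inj}. Its elements are invertible in $\End(L(\psi))\otimes\mathbb F$, and $K=R^0\Sigma^{-1}$ is Artinian. We have $\p_{\psi'}\neq\p_\psi$ for $\psi'\neq\psi$. So $K$ contains the projector $e$ onto the highest weight line.

By Lemma \ref{integ}(i), each $u\in R$ lies in a right $K$-module of finite length inside $RK$ which is stable by left multiplication by $R^0$. An element $s\in\Sigma$ acts injectively on it, hence bijectively, so $s^{-1}u\in RK$. Therefore $RK=R\Sigma^{-1}$ is an Ore localization of $R$, and it has the same Goldie rank.

By (\ref{fus}), $x_i^-\cur a$ is the sum of a term $y_i\cur a$ with values in $\End(L(\psi))\otimes\mathbb F$ and of terms that involve a shift. Let $f\in\CC[a]$ be a non-zero polynomial annihilating $x_i^-\cur a$ on $L(\psi)$. It annihilates $y_i\cur a$ and acts injectively on the other terms. The quotient of $K[a^{\pm1}]$ by the annihilator of $x_i^-\cur a$ is Artinian, by (\ref{kill}). Its idempotent corresponding to the part on which $f$ is nilpotent extracts $y_i\cur a$ from $x_i^-\cur a$. So all the values of $y_i\cur a$ lie in $RK$.

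The term $y_i\cur a$ is the current of $L(\psi)$ multiplied by an invertible function of $a$. So its values generate $L(\psi)\otimes\mathbb F$ from the highest weight line. We obtain $b_1,\dots,b_n\in RKe$ which, viewed as column vectors, form a basis of $L(\psi)\otimes\mathbb F$. The sum of the right ideals $b_kRK$ is then direct. Hence $r\geq n$.
\end{proof}

By (\ref{r1}), $L(\psi)$ has dimension $1$ exactly when all the $\psi_i$ are polynomials. A prime noetherian ring is a domain exactly when its Goldie rank is $1$. We obtain the following.

\begin{cor}\label{cprime}
The non-zero completely prime primitive ideals of $\U$ are the $P(\psi)$ with $\psi\in\mathfrak D$ polynomial.
\end{cor}

\begin{rem}
{\rm (i) For $\psi$ polynomial, $\Phi_\psi$ is a representation by scalar difference operators, of the kind used in \cite{GKLO,FT} to relate quantum affine algebras to Coulomb branches. So these representations account for all the proper primitive quotients of $\U$ which are domains.

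(ii) We expect the same parametrization for an arbitrary shift $\mu$, with $\nu-\mu$ a sum of simple coroots. This is not proved here: Section \ref{s5} uses the Hopf structure of $\U$.}
\end{rem}

\end{document}
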